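\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label={\normalfont(\arabic*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
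\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\title{\sc An order-theoretic characterization of total positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent By theorems of Walsh and of Roelands and Tiersma, the cones of Jordan algebras can be recognized by the existence of an order-reversing map. We show that the same property, in a group that need not be commutative, singles out total positivity. Let $S$ be a closed, pointed, dilation-invariant semigroup with nonempty interior in a graded nilpotent Lie group. The interior of $S$ is order anti-isomorphic to itself if and only if it is order isomorphic to the positive unipotent semigroup of a $\Theta$-positive structure in the sense of Guichard and Wienhard. No continuity or homogeneity of the anti-isomorphism is assumed. Symmetric cones are the commutative case, and Lusztig's totally positive semigroups are the polyhedral case. The proof rests on a Liouville theorem: unless a half-line splits off, every local order isomorphism between such groups is smooth and birational.
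\end{abstract}

\section{Introduction}

Inversion reverses the order of positive definite matrices. A series of recent results shows that, among ordered vector spaces, this phenomenon occurs only in Jordan algebras. In this paper we ask which ordered \emph{groups} admit an inversion, and we give the complete answer for Lie groups with dilations. The answer is a class of semigroups that arose in representation theory and higher Teichm\"uller theory. We discuss it from three points of view.

\paragraph{Order-theoretic perspective.}
The Koecher--Vinberg theorem identifies the homogeneous self-dual cones with the cones of Euclidean Jordan algebras \cite{FK}. Walsh showed that a finite-dimensional open cone is of this kind precisely when it has an order anti-automorphism that is homogeneous of degree $-1$ \cite{Wal18}, and later removed the homogeneity assumption \cite{Wal20}. Following work of Lemmens, Roelands and Wortel \cite{LRW}, Roelands and Tiersma \cite{RT} proved that, in any dimension, a homogeneous anti-automorphism characterizes the JB-algebras among the complete order unit spaces. Tiersma \cite{Tie} then treated C$^*$-algebras. All of these results depend on the convexity of the cone and the commutativity of addition.

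The statement of the problem needs neither. A \emph{homogeneous group} \cite{FS} is a simply connected Lie group $N$ whose Lie algebra has a grading $\fn=\bigoplus_{\lambda>0}\fn_\lambda$ by positive real numbers. It is nilpotent, and its \emph{dilations} $\delta_s$, $s>0$, are the automorphisms that act on $\fn_\lambda$ by $s^\lambda$. By a \emph{cone} in $N$ we mean a closed, dilation-invariant subsemigroup $S$ that has nonempty interior $\Omega$ and satisfies $S\cap S^{-1}=\{e\}$. It defines a left-invariant partial order and a strict version of it:
\[
x\le y\iff x^{-1}y\in S,\qquad x\ll y\iff x^{-1}y\in\Omega .
\]
We write $[x,y]=\{z:x\le z\le y\}$ and $(x,y)=\{z:x\ll z\ll y\}$. An \emph{order isomorphism} is a bijection $f$ such that $x\le y\iff f(x)\le f(y)$, and \emph{anti-isomorphisms} are defined similarly.

In $\R^n$ with scalar dilations, the cones are the proper convex cones. In general a cone need not be convex or generated by one-parameter semigroups, and we assume no regularity of its boundary.

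\paragraph{Lie-theoretic perspective.}
The totally nonnegative unipotent matrices form a cone in the group of upper unitriangular matrices. Lusztig \cite{Lus} constructed such a cone for every split real semisimple group. Guichard and Wienhard \cite{GW} placed these cones and the symmetric cones in one framework, called \emph{$\Theta$-positivity}, and found two further families. A $\Theta$-positive structure on a semisimple group $G$ provides a cone $U^{\ge0}$, with interior $U^{>0}$, in the unipotent radical $U$ of a parabolic subgroup; see Section~\ref{sec:theta}.

These authors characterize $\Theta$-positivity by semigroups and by families of diamonds in a given flag variety, and positive configurations of flags are studied further in \cite{GLW}. In those results the semisimple group is part of the data. Our main theorem constructs it from the order.

\begin{theorem}\label{thm:main}
Let $S$ be a cone in a homogeneous group $N$, with interior $\Omega$. The following are equivalent:
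\begin{enumerate}
\item $\Omega$ is order anti-isomorphic to itself;
\item $\Omega$ is order anti-isomorphic to the interior of a cone in some homogeneous group;
\item $\Omega$ is order isomorphic to the bounded interval $(e,y)$ for some $y\in\Omega$;
\item there are a semisimple group with a $\Theta$-positive structure and a diffeomorphism $N\to U$ that is an order isomorphism and carries $\Omega$ onto $U^{>0}$.
\end{enumerate}
\end{theorem}

The map in (4) cannot always be a homomorphism (Example~\ref{ex:heis}). It can be when $S$ is generated in degree one. Recall that $N$ is \emph{stratified} if $\fn_1$ generates $\fn$.

\begin{corollary}\label{cor:strat}
Let $N$ be stratified and let $\cC\subset\fn_1$ be a closed pointed convex cone with nonempty interior. Let $\Omega$ be the interior of the closed semigroup $S_\cC$ generated by $\exp\cC$.
\begin{enumerate}
\item $\Omega$ is order anti-isomorphic to itself if and only if some isomorphism of stratified groups carries $(N,S_\cC)$ onto the pair $(U,U^{\ge0})$ of a $\Theta$-positive structure.
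\item If $\cC$ is polyhedral, this happens if and only if $\cC$ is spanned by a basis $X_1,\dots,X_r$ of $\fn_1$ such that $\fn$ is presented by the Serre relations
\[
(\ad X_i)^{1-a_{ij}}X_j=0\qquad(i\ne j)
\]
of a Cartan matrix $(a_{ij})$ of finite type. In that case $S_\cC$ is Lusztig's semigroup.
\end{enumerate}
\end{corollary}

Thus the existence of one order-reversing map forces the Serre relations and leads to the Cartan--Killing list. For instance, when $\dim\fn_1=2$ exactly four groups occur, of types $A_1\times A_1$, $A_2$, $B_2$ and $G_2$. By the classification in \cite{GW}, the semigroups in (1) are the products of those in the following table. Commutative $N$ gives the first row, so we also obtain a new proof that the cones considered by Walsh are symmetric.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|}
\hline
\textbf{Generating cone $\cC$} & \textbf{Simple group $G$}\\ \hline
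irreducible symmetric cone & Hermitian of tube type\\ \hline
orthant & split\\ \hline
orthant $\times$ Lorentz cone & indefinite orthogonal\\ \hline
half-line $\times$ irreducible symmetric cone of rank $3$ & restricted root system $F_4$\\ \hline
\end{tabular}
\end{center}

\paragraph{Geometric perspective.}
The main difficulty is that the maps in Theorem~\ref{thm:main} are given only as maps of partially ordered sets. For convex cones, the regularity of order isomorphisms is a classical subject \cite{Ale,Zee,Rot}; see \cite{MS} for local order isomorphisms of operators. On stratified groups, Liouville theorems are known for sufficiently smooth maps that preserve a geometric structure \cite{Tan,CDKR2,OW}, and for nondegenerate Sobolev maps of certain flag manifolds \cite{KMX}. Metric inversions have been used to characterize the boundaries of rank one symmetric spaces \cite{CDKR1,Fre}.

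We prove a Liouville theorem for all cones. The only obstruction is a half-line factor (Definition~\ref{def:reduced}), which can be reparametrized by any increasing bijection. We call a cone without such a factor \emph{reduced}.

\begin{theorem}\label{thm:liouville}
Let $N$ and $N'$ be homogeneous groups with reduced cones. Every order isomorphism between connected open subsets of $N$ and $N'$ is a diffeomorphism. In exponential coordinates it agrees with a birational map.
\end{theorem}

All groups in this paper are finite-dimensional, so our results do not contain the infinite-dimensional theorem of \cite{RT}. Dilations are used throughout, and we make no claim about ordered Lie groups without them.

\medskip
\textbf{Outline of proof.} In Section~\ref{sec:inf} we linearize the condition of preserving the order at those points of $\partial S$ that can be touched by a ball. This gives a system of linear inequalities between the values of a vector field at pairs of points. The key result, Proposition~\ref{prop:elliptic}, is an ellipticity property of this system, valid for every reduced cone. It implies a mean value inequality, and it shows that the infinitesimal automorphisms form a finite-dimensional Lie algebra $\fg$ of polynomial vector fields.

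The linearization involves no derivatives, so it applies to arbitrary order isomorphisms near the identity. In Section~\ref{sec:reg} we use it in a compactness argument to prove Theorem~\ref{thm:liouville}.

In Section~\ref{sec:proof}, an isomorphism of $\Omega$ with a bounded interval supplies a point at infinity, and the absence of lines in $S$ then forces $\fg$ to be semisimple. Building a Lie algebra from polynomial vector fields in this way goes back to Koecher \cite{Koe}. A theorem from \cite{GW} identifies the semigroup once the flag variety has been constructed.

\section{Preliminaries}

\subsection{Cones in homogeneous groups}

We identify $N$ with $\fn$ by the exponential map. The group law is then polynomial, and Lebesgue measure is invariant under left and right translations. We rescale the grading so that all weights lie in an interval $[1,w]$. Let $D$ be the derivation that acts on $\fn_\lambda$ by $\lambda$. Fix a Euclidean norm for which the $\fn_\lambda$ are orthogonal, and put $B_r=\delta_r\{x:|x|<1\}$. Note that $B_r$ is convex. The letter $C$ denotes constants that may change from line to line.

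The left translations $L_x$ and the dilations are order automorphisms of $N$. The set $S^{-1}$ is a cone that defines the opposite order.

\begin{lemma}\label{lem:basic}
Let $S$ be a cone in $N$, and let $V\subset N$ be open.
\begin{enumerate}
\item We have $S\Omega\cup\Omega S\subset\Omega$ and $S=\overline\Omega$, and $\Omega$ is connected.
\item The intervals $[x,y]$ are compact.
\item If an increasing sequence in $V$ has supremum $x$ in $V$, then it converges to $x$. The same holds for decreasing sequences and infima.
\item Every order isomorphism $f$ from $V$ onto an open subset of a homogeneous group with a cone is a homeomorphism, and $x\ll y\iff f(x)\ll f(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first inclusion is clear. For $y\in\Omega$ we have $\delta_sy\to e$ as $s\to0$, so $S=\overline\Omega$. Any $x,y\in\Omega$ are joined to $xy$ by the paths $x\delta_s(y)$ and $\delta_s(x)y$, where $0\le s\le1$.

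(2) If the closed set $[e,y]$ were unbounded, there would be $z_m\in[e,y]$ and $r_m\to0$ with $\delta_{r_m}z_m\to z\neq e$. Then $z\in S$ and $z^{-1}=\lim\delta_{r_m}(z_m^{-1}y)\in S$, which is impossible.

(3) The sequence $(x_m)$ lies in $[x_1,x]$, and any two of its cluster points dominate each other. So it converges to some $z$ with $x_m\le z\le x$. Put $g=z^{-1}x\in S$. For $s<1$ close to $1$, the point $z\delta_s(g)$ is an upper bound that lies in $V$. Hence $zg\le z\delta_s(g)$, that is, $g\le\delta_sg$. Iterating gives $g\le\delta_{s^m}g\to e$, so $g=e$.

(4) Given $x\in V$, choose an increasing sequence $x_m\ll x$ and a decreasing sequence $x_m'\gg x$ in $V$, both converging to $x$. Their supremum and infimum are $x$, so $f(x_m)$ and $f(x'_m)$ converge to $f(x)$ by (3). The neighbourhood $V\cap(x_m,x'_m)$ of $x$ is mapped into $[f(x_m),f(x'_m)]$, and these compact sets decrease to $\{f(x)\}$. So $f$ is continuous, and likewise $f^{-1}$. Finally, $\ll$ is the interior of the relation $\le$.
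\end{proof}

We will also use that, on any open set, $\le$ is the closure of $\ll$.

\subsection{Half-line factors}

We write $\R_+=[0,\infty)$.

\begin{definition}\label{def:reduced}
The cone $S$ has a \emph{half-line factor} if there are a dilation-invariant connected normal subgroup $N_0$ of codimension one and a vector $Z\notin\fn_0$ such that, with $S_0=S\cap N_0$,
\[
S=\exp(\R_+Z)\,S_0=S_0\exp(\R_+Z).
\]
Otherwise $S$ is \emph{reduced}.
\end{definition}

\begin{lemma}\label{lem:split}
For every cone $S$ in $N$ there are $m\ge0$, a possibly trivial homogeneous group $N_0$ with a reduced cone, and a diffeomorphism $N_0\times\R^m\to N$ that sends $(e,0)$ to $e$ and is an order isomorphism for the product order.
\end{lemma}

\begin{proof}
In the situation of Definition~\ref{def:reduced}, intersecting with the cosets of $N_0$ gives $\exp(tZ)S_0=S_0\exp(tZ)$ for $t\ge0$. So conjugation by $\exp(\R Z)$ preserves $S_0$. It follows that $S_0$ is a cone in $N_0$ and that $(x,t)\mapsto x\exp(tZ)$ is an order isomorphism $N_0\times\R\to N$. Now use induction on the dimension.
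\end{proof}

We will cancel these factors with the following refinement theorem. A partially ordered set is \emph{connected} if its comparability graph is connected, as is the case for any directed set.

\begin{theorem}[Hashimoto \cite{Has}]\label{thm:hash}
If two finite products $\prod_iA_i$ and $\prod_jA'_j$ of connected partially ordered sets are isomorphic, then there are partially ordered sets $Z_{ij}$ with $A_i\cong\prod_jZ_{ij}$ and $A'_j\cong\prod_iZ_{ij}$.
\end{theorem}

\subsection{Flow-invariant sets}

Let $A$ be a closed subset of a smooth manifold. A covector $\nu$ at $p\in A$ is a \emph{proximal normal} if, in a chart, $\nu(q-p)\le\kappa|q-p|^2$ for some $\kappa$ and all $q\in A$ near $p$. This does not depend on the chart.

\begin{theorem}[Bony \cite{Bon}; see \cite{Red}]\label{thm:bony}
Let $X$ be a smooth vector field such that $\nu(X(p))\le0$ for all $p\in A$ and all proximal normals $\nu$ at $p$. Then every integral curve of $X$ that starts in $A$ stays in $A$ in forward time.
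\end{theorem}

\subsection{$\Theta$-positivity}\label{sec:theta}

Let $G$ be a connected semisimple real Lie group with trivial centre. Let $P=LU$ and $P^-=LU^-$ be opposite parabolic subgroups that contain no simple factor of $G$, and let $\Theta$ be the set of simple restricted roots that are not roots of $L$. There is an element $H$ in the centre of $\fl$ whose eigenvalues on $\fg$ are integers and whose positive eigenspaces stratify $\fu$. The first layer is the sum of irreducible $L^\circ$-modules $\fu_\alpha$, $\alpha\in\Theta$, where $L^\circ$ is the identity component of $L$.

A \emph{$\Theta$-positive structure} is a choice of a nonzero closed pointed $L^\circ$-invariant convex cone $c_\alpha\subset\fu_\alpha$ for each $\alpha\in\Theta$. The semigroup generated by the sets $\exp c_\alpha$ is denoted by $U^{\ge0}$, and its interior by $U^{>0}$. When $G$ is split and $P$ is minimal, this is Lusztig's semigroup. Put
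\[
O=\{x\in U:\fp^-+\Ad(x)\fp^-=\fg\},
\]
the intersection of $U$ with the open $(P^-,P^-)$-double coset.

\begin{theorem}[{Guichard--Wienhard \cite[Theorems 1.1--1.4]{GW}}]\label{thm:GW}\leavevmode
\begin{enumerate}
\item Given a $\Theta$-positive structure, $P$ is conjugate to $P^-$, the set $U^{>0}$ is a connected component of $O$, and $U^{\ge0}$ is its closure.
\item Let $G$ be simple, and let $T\subset U$ be a closed $L^\circ$-invariant semigroup with $T\cap T^{-1}=\{e\}$ whose interior is nonempty and contained in $O$. Then $T=U^{\ge0}$ for a $\Theta$-positive structure on $G$.
\end{enumerate}
\end{theorem}

Projecting to the first layer shows that $U^{\ge0}$ contains no invertible element other than $e$. So it is a cone in our sense.

\section{Infinitesimal automorphisms}\label{sec:inf}

In this section we derive the linear inequalities satisfied by small order isomorphisms and establish their ellipticity. We then draw two consequences from it. We write a vector field on an open set $V\subset N$ as a function $u\colon V\to\fn$, so that its integral curves solve $\dot x=x\cdot u(x)$.

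\subsection{Normals and the linearized problem}

Consider the four closed, dilation-invariant sets
\begin{equation}\label{eq:four}
S,\qquad N\setminus\Omega,\qquad S^{-1},\qquad N\setminus\Omega^{-1}.
\end{equation}
If $A$ is one of them, then order isomorphisms between open subsets of $N$ preserve the relation $x^{-1}y\in A$, by Lemma~\ref{lem:basic}(4).

\begin{definition}
A \emph{normal} is a pair $(h,a)\in N\times\fn^*$ such that, for some set $A$ in \eqref{eq:four} and some $\kappa\ge0$, we have $h\in A$ and
\[
a(X)\le\kappa|X|^2\quad\text{whenever }\exp(-X)h\in A .
\]
An \emph{arc} is a real analytic curve $(h_t,a_t)$ of normals, defined on an open interval containing $0$, along which $\kappa$ can be chosen locally bounded. Its \emph{velocity} is $\dot h_0h_0^{-1}\in\fn$.
\end{definition}

The inequality is automatic for $X$ outside a neighbourhood of $0$, after increasing $\kappa$. So normals are just the proximal normals of the four sets, read in the chart $X\mapsto\exp(-X)h$.

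Every normal $(h,a)$ lies on the \emph{dilation arc} $(\delta_{e^t}h,\,a\circ\delta_{e^{-t}})$, whose velocity is
\begin{equation}\label{eq:Y}
Y(h)=\sum_{j\ge0}\frac{(\ad h)^jDh}{(j+1)!}.
\end{equation}
The component of weight $\lambda$ of $Y(h)$ is $\lambda h_\lambda$ plus a polynomial in the components of $h$ of lower weight. Hence $Y\colon N\to\fn$ is an analytic diffeomorphism.

For a function $u$ with values in $\fn$, put
\[
\Delta_hu(x)=u(x)-\Ad(h)\,u(xh).
\]
This operator commutes with left translations. For a map $f$ with $f(x)=x\exp\xi(x)$, we call $\xi$ the \emph{displacement} of $f$. Suppose that $f$ is an order isomorphism between open subsets of $N$ and that $|\xi|\le\eps\le1$. Then
\[
f(x)^{-1}f(xh)=\exp(-\xi(x))\exp\bigl(\Ad(h)\xi(xh)\bigr)h=\exp\bigl(-\Delta_h\xi(x)+O(\eps^2)\bigr)h .
\]
If $(h,a)$ is a normal for $A$, the left side lies in $A$. Therefore
\begin{equation}\label{eq:lin}
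a(\Delta_h\xi(x))\le C\eps^2
\end{equation}
whenever $x$ and $xh$ are in the domain of $f$. The constant is uniform on compact parts of an arc.

Let $\fg(V)$ be the set of smooth vector fields on $V$ whose local flow $\varphi_t$ is, for every $t$, an order isomorphism from its domain onto its image.

\begin{lemma}\label{lem:inf}
For a smooth vector field $u$ on $V$ the following are equivalent:
\begin{enumerate}
\item $u\in\fg(V)$;
\item $a(\Delta_hu(x))=0$ for all normals $(h,a)$ and all $x$ with $x,xh\in V$;
\item $a(\Delta_hu(x))\le0$ for all such $(h,a)$ and $x$.
\end{enumerate}
In particular, $\fg(V)$ is a Lie algebra.
\end{lemma}

\begin{proof}
To deduce (2) from (1), apply \eqref{eq:lin} to $\varphi_t$ on a relatively compact open set containing $x$ and $xh$, divide by $t$, and let $t\to0$ from both sides. Clearly (2) implies (3).

Assume (3), and let two points $x,y$ move with the flow. Then $h=x^{-1}y$ satisfies $\dot h=-\Delta_hu(x)\cdot h$. Theorem~\ref{thm:bony}, applied to $V\times V$ in the coordinates $(x,h)$, shows that the conditions $h\in S$ and $h\notin\Omega$ persist in forward time. So for $t>0$ the map $\varphi_t$ preserves $\le$, while $\varphi_t^{-1}$ preserves $\ll$ and hence $\le$. This proves (1).

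By (2), $\fg(V)$ is a vector space. If $u,v\in\fg(V)$, then $\varphi_t^*v$ satisfies (2) on its domain. Differentiating in $t$ gives $[u,v]\in\fg(V)$.
\end{proof}

\subsection{Ellipticity}

The next proposition is the only place where we use the definition of a reduced cone.

\begin{proposition}\label{prop:elliptic}
Let $S$ be reduced, and let $k\in\fn^*$ be nonzero. There are finitely many arcs $(h^i_t,a^i_t)$, with velocities outside $\ker k$, such that every element of $\fn^*$ is a nonnegative linear combination of the $a^i_0$.
\end{proposition}

\begin{proof}
Suppose not. By separation and compactness of the unit sphere, there is $Z\ne0$ such that
\begin{equation}\label{eq:fail}
a_0(Z)\le0\quad\text{for every arc with velocity outside }\ker k .
\end{equation}
The set $\Sigma=\{h:k(Y(h))=0\}$ is a closed analytic hypersurface in $N$. We call the curves $t\mapsto\exp(tZ)h$ \emph{lines}.

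\emph{Step 1: along a segment of a line that misses $\Sigma$, membership in $S$ is constant, and so is membership in $S^{-1}$.} Applying \eqref{eq:fail} to dilation arcs, we see that $a(Z)\le0$ for every normal $(h,a)$ with $h\notin\Sigma$. By Theorem~\ref{thm:bony}, applied in $N\setminus\Sigma$, each set in \eqref{eq:four} is preserved along such a segment as $t$ decreases. In particular $\Omega$ is preserved as $t$ increases. Nearby segments also miss $\Sigma$, so $S=\overline\Omega$ is preserved as $t$ increases. The same argument applies to $S^{-1}$.

\emph{Step 2: near some point $h_0\in\Sigma$, the lines are transverse to $\Sigma$ and $S$ is one of the two closed sides of $\Sigma$.} Some line meets both $\Omega$ and $N\setminus S$. Otherwise $\exp(\R Z)\Omega\subset S$, and then $\exp(\R Z)\subset S$, which is impossible. Nearby lines have the same property, so by Sard's theorem we may choose the line transverse to $\Sigma$.

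Take a compact segment of it that runs from $\Omega\setminus\Sigma$ to $N\setminus(S\cup\Sigma)$. It crosses $\Sigma$ finitely often. Mark its endpoints and one point between any two consecutive crossings. Since $\partial S$ is closed and nowhere dense, a small perturbation of the line moves all marked points off $\partial S$ and keeps the other properties. There are now two consecutive marked points, one in $\Omega$ and one in $N\setminus S$. The segment between them crosses $\Sigma$ once, transversely, at a point $h_0$. This remains true for all nearby segments, and Step 1 gives the claim.

\emph{Step 3: $\Sigma$ is a dilation-invariant normal subgroup, its Lie algebra is $\ker k$, and $k(Z)\neq0$.} For $h\in\Sigma$ near $h_0$, let $a_h$ be the covector that vanishes on $(T_h\Sigma)h^{-1}$ and has $a_h(Z)=1$. By Step 2, the pair $(h,a_h)$ is a normal for one of the two sides $S$ and $N\setminus\Omega$. Every analytic curve in this part of $\Sigma$ therefore gives an arc. By \eqref{eq:fail} its velocity lies in $\ker k$, so
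\[
(T_h\Sigma)h^{-1}=\ker k\qquad\text{for }h\in\Sigma\text{ near }h_0 .
\]
In particular $k(Z)\ne0$. Moreover, the right-invariant fields with values in $\ker k$ are tangent to this part of $\Sigma$, so $\ker k$ is a subalgebra. A subalgebra of codimension one in a nilpotent Lie algebra contains $[\fn,\fn]$. Thus $k$ and $k\circ D$ vanish on $[\fn,\fn]$, and \eqref{eq:Y} shows that $\Sigma$ is the normal subgroup $\ker(k\circ D)$. Comparing tangent spaces gives $\ker(k\circ D)=\ker k$, so $\Sigma$ is dilation-invariant.

\emph{Step 4: $S$ has a half-line factor.} Put $N_0=\Sigma$ and $S_0=S\cap N_0$. We normalize $k(Z)=1$ and view $k$ as a homomorphism $N\to\R$. If $S$ contains a point where $k>0$, then by dilation it contains such points arbitrarily close to $e$. Step 1 then gives $\exp(\R_+Z)\subset S$. Similarly, a point of $S$ where $k<0$ gives $\exp(-\R_+Z)\subset S$. Exactly one of these cases occurs.

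The conclusion of Step 1 is unchanged when $k$ and $Z$ change sign, so we may assume that $k\ge0$ on $S$ and $\exp(\R_+Z)\subset S$. Since $S$ is a closed semigroup, Step 1 yields
\[
S=\exp(\R_+Z)S_0\qquad\text{and}\qquad S^{-1}=\exp(-\R_+Z)S_0^{-1}.
\]
This contradicts the assumption that $S$ is reduced.
\end{proof}

\subsection{A mean value inequality}

Let $\Lambda\subset\fn^*$ consist of the coordinate functionals and their negatives. We now bound the value of an approximate solution at a point by an average over an open set.

\begin{proposition}\label{prop:mean}
Let $S$ be reduced. There are a compact set $Q\subset N$ containing $e$, a finite union $\Gamma$ of compact parts of arcs, a constant $C$, and smooth functions $K_\lambda\colon N\to\fn^*$ supported in $Q$, for $\lambda\in\Lambda$, with the following property. Let $\eps\ge0$, and let $u\colon V\to\fn$ be a continuous function such that
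\begin{equation}\label{eq:approx}
a(\Delta_hu(y))\le\eps\qquad\text{for all }(h,a)\in\Gamma\text{ and all $y$ with }y,yh\in V .
\end{equation}
Then, whenever $xQ\subset V$,
\[
\lambda(u(x))\le\int_NK_\lambda(p)\bigl(u(xp)\bigr)\,dp+C\eps .
\]
\end{proposition}

\begin{proof}
By left invariance we may take $x=e$. Call a linear functional $\ell$ on continuous $\fn$-valued functions \emph{good} if there are $Q,\Gamma,C,K$ as above such that $\ell(u)\le\int K(p)(u(p))\,dp+C\eps$ for all $u$ satisfying \eqref{eq:approx} on an open set containing $Q$. Finite sums of good functionals are good. We show by downward induction on $d$ that
\[
\ell(u)=\int_{\R^d}\mu(z)\bigl(u(\psi(z))\bigr)\,dz
\]
is good whenever $\psi$ is a smooth immersion of an open subset of $\R^d$ into $N$, and $\mu$ is a smooth $\fn^*$-valued function with compact support in that subset. The case $d=0$ proves the proposition.

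By a partition of unity, it suffices to treat functions $\mu$ supported in a small neighbourhood of a given point $z_0$. For $d=\dim N$ the assertion is a change of variables. Let $d<\dim N$. Choose $k\ne0$ that vanishes on $\psi(z_0)^{-1}d\psi_{z_0}(\R^d)$, and take the arcs given by Proposition~\ref{prop:elliptic}. Each map $(z,t)\mapsto\psi(z)h^i_t$ is an immersion near $(z_0,0)$.

The covectors $a^i_0$ contain a basis and satisfy a linear relation with strictly positive coefficients. Both properties persist, smoothly, for the $a_t^i$ with $t$ small. Expand $\mu(z)$ in the basis, and add a large multiple of the relation times a cutoff function in $z$. This gives
\[
\mu(z)=\sum_ic_i(z,t)\,a^i_t,
\]
where the $c_i$ are smooth, nonnegative and supported near $z_0$ in the variable $z$.

Let $\rho\ge0$ be a smooth function of $t$ with integral $1$, supported near $0$. Include the corresponding parts of the arcs in $\Gamma$, and include in $Q$ all points at which $u$ is evaluated below. By \eqref{eq:approx},
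\begin{align*}
\ell(u)&=\sum_i\iint\rho(t)c_i(z,t)\,a^i_t\bigl(u(\psi(z))\bigr)\,dz\,dt\\
&\le\sum_i\iint\rho(t)c_i(z,t)\,a^i_t\bigl(\Ad(h^i_t)\,u(\psi(z)h^i_t)\bigr)\,dz\,dt+C\eps .
\end{align*}
Each of the last integrals is a functional of the same kind in dimension $d+1$, and so it is good.
\end{proof}

\subsection{Finite-dimensionality}

A vector field $u$ on $N$ has \emph{degree} $d$ if $\delta_s^*u=s^du$, that is, if $u(\delta_sx)=s^d\delta_su(x)$. In exponential coordinates with weights $w_j$, the field $x^\beta\partial_j$ has degree $\sum_i\beta_iw_i-w_j$. Only finitely many of these monomial fields have degree below a given bound.

\begin{theorem}\label{thm:finite}
Let $S$ be reduced. Then $\fg:=\fg(N)$ is a finite-dimensional Lie algebra of polynomial vector fields, graded by degree. For every nonempty connected open set $V$, the restriction map $\fg\to\fg(V)$ is bijective.
\end{theorem}

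\begin{proof}
We first show that there are $r>1$ and $C$ such that
\begin{equation}\label{eq:doubling}
\sup_{B_r}|u|\le C\sup_{B_1}|u|\qquad\text{for all }u\in\fg(N).
\end{equation}
Let $x_0\in\partial B_1$, and let $k(X)$ be the derivative of $|x_0\exp(tX)|^2$ at $t=0$. Then $k\neq0$. Let $(h_t,a_t)$ be an arc with velocity outside $\ker k$. The curve $x_0h_th_0^{-1}$ crosses $\partial B_1$ transversely at $t=0$. Hence there are a neighbourhood $W$ of $x_0$ and nonempty open intervals $J,J'$ such that
\[
xh_th_{t'}^{-1}\in B_1\qquad\text{for }x\in W,\ t\in J,\ t'\in J'.
\]
Put $b_t=a_t\circ\Ad(h_t)$. By Lemma~\ref{lem:inf} we have $a_t(u(x))=b_t(u(xh_t))$ for all $x$ and $t$. By analyticity, the span of the $a_t$ is the same over every open interval of parameters, and so is the span of the $b_t$. We can therefore write $a_0=\sum_ic_ia_{t_i}$ with $t_i\in J$, and $b_{t_i}=\sum_jc_{ij}b_{t'_j}$ with $t'_j\in J'$. Then
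\[
a_0(u(x))=\sum_{i,j}c_ic_{ij}\,b_{t'_j}\bigl(u(xh_{t_i})\bigr)=\sum_{i,j}c_ic_{ij}\,a_{t'_j}\bigl(u(xh_{t_i}h_{t'_j}^{-1})\bigr).
\]
So $|a_0(u(x))|\le C\sup_{B_1}|u|$ on $W$. By Proposition~\ref{prop:elliptic}, finitely many such covectors $a_0$ span $\fn^*$. Compactness of $\partial B_1$ now gives \eqref{eq:doubling}.

A nonzero field of degree $d$ in $\fg(N)$ satisfies $r^d\le C$ by \eqref{eq:doubling}. Hence the homogeneous polynomial fields in $\fg(N)$ span a finite-dimensional space $\fg'$.

Let $u\in\fg(V)$ with $e\in V$. If the Taylor series of $u$ at $e$ is nonzero, let $u_d$ be its homogeneous part of lowest degree. Then $s^{-d}\delta_s^*u\to u_d$ locally uniformly on $N$ as $s\to0$, so $u_d\in\fg'$ by Lemma~\ref{lem:inf}. Subtract $u_d$ and repeat. After finitely many steps we find that $u$ has the same Taylor series at $e$ as an element of $\fg'$.

In particular $\fg'$ contains every polynomial field in $\fg(N)$, so it is invariant under left translations. Consequently, for any $V$, every $u\in\fg(V)$ agrees to infinite order with an element of $\fg'$ at each point of $V$. All derivatives of $u$ of sufficiently high order thus vanish on $V$. If $V$ is connected, then $u$ is a polynomial and belongs to $\fg'$.
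\end{proof}

The algebra $\fg$ contains the right-invariant fields, which generate the left translations. It also contains the Euler field $E$, which generates the dilations. For $x\in N$ we put
\[
\fp_x=\{u\in\fg:u(x)=0\}.
\]
This is a subalgebra of codimension $\dim N$ that depends continuously on $x$.

\section{Regularity of order isomorphisms}\label{sec:reg}

In this section $S$ is reduced. We show that order isomorphisms close to the identity are Lipschitz, using the compactness and iteration method of elliptic regularity theory (compare \cite{AL}). We then deduce Theorem~\ref{thm:liouville}.

\subsection{Maps close to the identity}

Fix $R>2$ with $\overline{B_2}\,Q\subset B_R$, where $Q$ is as in Proposition~\ref{prop:mean}. Call $f$ \emph{$\eps$-small} if it is an order isomorphism from $B_R$ onto an open subset of $N$ and its displacement $\xi$ satisfies $|\xi|\le\eps$.

\begin{lemma}\label{lem:compact}
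For every $\theta>0$ there is $\eps_0>0$ with the following property. If $f$ is $\eps$-small and $0<\eps\le\eps_0$, then $\sup_{B_2}|\xi-u|\le\theta\eps$ for some $u\in\fg$.
\end{lemma}

\begin{proof}
Otherwise there are $\eps_m$-small counterexamples with $\eps_m\to0$. After passing to a subsequence, the functions $u_m=\xi_m/\eps_m$ converge weak$^*$ in $L^\infty(B_R)$ to a function $u$. By \eqref{eq:lin}, for each normal $(h,a)$ we have $a(\Delta_hu)\le0$ almost everywhere.

Let $\rho\ge0$ be a smooth approximate identity. The mollification $x\mapsto\int\rho(z)u(zx)\,dz$ is smooth and satisfies these inequalities everywhere on a slightly smaller ball. By Lemma~\ref{lem:inf} and Theorem~\ref{thm:finite}, it is the restriction of an element of $\fg$. Since $\fg$ is finite-dimensional, $u$ also agrees almost everywhere with an element of $\fg$, which we again call $u$.

Now $u$ satisfies the equalities in Lemma~\ref{lem:inf}(2). Hence $u_m-u$ satisfies \eqref{eq:approx} on $B_R$ with error $C\eps_m$. For $x\in\overline{B_2}$ and $\lambda\in\Lambda$ we obtain
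\[
\lambda\bigl((u_m-u)(x)\bigr)\le\int K_\lambda(x^{-1}q)\bigl((u_m-u)(q)\bigr)\,dq+C\eps_m .
\]
The kernels $K_\lambda(x^{-1}\,\cdot\,)$ form a compact subset of $L^1(B_R)$, so the right side tends to $0$ uniformly in $x$. Thus $u_m\to u$ uniformly on $B_2$, a contradiction.
\end{proof}

In the rest of this section, sums and differences of points refer to exponential coordinates.

\begin{lemma}\label{lem:lip}
There are $\eps_1>0$ and $C$ such that every $\eps$-small map $f$ with $\eps\le\eps_1$ satisfies
\[
|f(x)-f(e)-x|\le C\eps|x|\qquad\text{for }x\in B_1 .
\]
\end{lemma}

\begin{proof}
Put $\eps_{(j)}=R^{-2wj}\eps$. We construct $\eps_{(j)}$-small maps $f_j$, starting from $f_0=f$. The constants $C$ below do not depend on $\theta\in(0,1]$.

Given $f_j$, choose $u_j\in\fg$ by Lemma~\ref{lem:compact}, and let $g_j$ be its time-one flow. We have $\sup_{B_2}|u_j|\le2\eps_{(j)}$, and $\fg$ is finite-dimensional. So if $\eps_1$ is small, then $g_j$ and $g_j^{-1}$ are defined on $B_2$, and $g_j-\id$ is $C\eps_{(j)}$-Lipschitz there. Moreover $g_j(x)=x\exp(u_j(x)+O(\eps_{(j)}^2))$. It follows that $g_j^{-1}f_j$ is an order isomorphism on $B_1$ with displacement at most $C(\theta+\eps_1)\eps_{(j)}$. Put
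\[
f_{j+1}=\delta_R\,g_j^{-1}f_j\,\delta_{1/R}.
\]
Its displacement on $B_R$ is at most $CR^w(\theta+\eps_1)\eps_{(j)}$. This is at most $\eps_{(j+1)}$ if first $\theta$ and then $\eps_1$ are chosen small enough.

Let $F_j=\delta_{R^{-j}}f_j\delta_{R^j}$ and $G_j=\delta_{R^{-j}}g_j\delta_{R^j}$. Then $F_j=G_jF_{j+1}$ on $B_{R^{-j}}$, and $F_{j+1}$ maps this ball into $B_{2R^{-j}}$. On the latter ball, $G_j-\id$ is Lipschitz with constant $CR^{wj}\eps_{(j)}=CR^{-wj}\eps$.

Given $x\in B_1\setminus\{e\}$, choose $m\ge1$ with $x\in B_{R^{1-m}}\setminus B_{R^{-m}}$. Then $|x|\ge R^{-wm}$. The vectors $d_j=F_j(x)-F_j(e)$ satisfy
\[
|d_m-x|\le C\eps_{(m)}\le C\eps|x|,\qquad |d_j-d_{j+1}|\le CR^{-wj}\eps\,|d_{j+1}|\quad(0\le j<m).
\]
Since $\sum_jR^{-wj}$ converges, we conclude that $|d_0-x|\le C\eps|x|$.
\end{proof}

\subsection{Flows and the Liouville theorem}

The averaging argument in the next proof is due to Bochner and Montgomery; see \cite[Chapter V]{MZ}.

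\begin{proposition}\label{prop:flow}
Let $(f_t)$ be a continuous local flow on an open subset of $N$ that consists of order isomorphisms. Near each point, and for small $|t|$, it is the flow of an element of $\fg$.
\end{proposition}

\begin{proof}
After conjugating by a left translation and a dilation, we may assume that the point is $e$ and that $f_t$ is defined near $\overline{B_2}\,\overline{B_R}$ for small $|t|$. On this set its displacement is bounded by some $\eps(t)$ that tends to $0$ with $t$.

Apply Lemma~\ref{lem:lip} to $L_z^{-1}f_tL_z$ for $z\in B_2$. The maps $L_z$ and their inverses have uniformly bounded first and second derivatives on bounded sets, so we get
\[
\limsup_{x\to z}\frac{|(f_t-\id)(x)-(f_t-\id)(z)|}{|x-z|}\le C\eps(t).
\]
Since $B_2$ is convex, there is $T>0$ such that $f_t-\id$ is $\frac12$-Lipschitz on $B_2$ for $|t|\le2T$.

The map $\Psi(x)=\int_0^Tf_s(x)\,ds$ therefore satisfies $|\Psi(x)-\Psi(x')|\ge\frac T2|x-x'|$ on $B_2$. For $x\in B_1$ and small $|t|$ we also have
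\[
\Psi(f_t(x))-\Psi(x)=\int_T^{T+t}f_s(x)\,ds-\int_0^tf_s(x)\,ds=O(t).
\]
Hence $|f_t(x)-x|\le C|t|$ on $B_1$. After conjugating by a further dilation, we may assume that $f_t$ is $C|t|$-small.

By Lemma~\ref{lem:compact} and Theorem~\ref{thm:finite}, there are $t_m\downarrow0$ and $u\in\fg$ such that $(f_{t_m}-\id)/t_m\to u$ uniformly on $B_2$. Here $u$ is expressed in exponential coordinates. For $x\in B_1$, small $t>0$ and $l=\lfloor t/t_m\rfloor$, we have
\[
f_{lt_m}(x)-x=\sum_{j<l}(f_{t_m}-\id)(f_{jt_m}(x)).
\]
Letting $m\to\infty$ gives $f_t(x)-x=\int_0^tu(f_s(x))\,ds$. Negative times follow by taking inverses.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
Let $f\colon V\to V'$ be an order isomorphism, and let $X_1,\dots,X_n$ be a basis of $\fn$. By Lemma~\ref{lem:basic}(4), the maps $f^i_t=fL_{\exp tX_i}f^{-1}$ form continuous local flows of order isomorphisms. They are smooth by Proposition~\ref{prop:flow}. For $x\in V$, the identity
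\[
f\bigl(\exp(t_1X_1)\cdots\exp(t_nX_n)x\bigr)=f^1_{t_1}\cdots f^n_{t_n}(f(x))
\]
shows that $f$ is smooth near $x$. By symmetry $f$ is a diffeomorphism. So far we have not used that $V$ is connected.

Let $\fg'$ and $\fp'_x$ be the algebras attached to $N'$. By Theorem~\ref{thm:finite}, $f$ induces an isomorphism $\sigma\colon\fg\to\fg'$ with $\sigma(\fp_x)=\fp'_{f(x)}$. The map $j\colon x\mapsto\fp_x$ extends to a morphism from the complexification $N_\C$ to a Grassmannian of $\fg_\C$. This morphism is injective, because $\fp_x$ contains the translate $(L_x)_*E$, whose only zero is $x$. So $j$ is birational onto the closure of its image, and the same holds for the map $j'$ attached to $N'$. Since $V$ and $V'$ are Zariski dense, $\sigma$ carries the first closure onto the second. Hence $f=(j')^{-1}\circ\sigma\circ j$ is birational.
\end{proof}

\begin{corollary}\label{cor:nofactor}
If $S$ is reduced, no nonempty open subset $V$ of $N$ is order isomorphic to a product $A\times\R$ of partially ordered sets.
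\end{corollary}

\begin{proof}
Suppose that $V\cong A\times\R$. Fix $p\in A$, and let $\gamma(t)\in V$ correspond to $(p,t)$. By Lemma~\ref{lem:basic}(3), $\gamma(t)\to\gamma(0)$ as $t\downarrow0$. Choose $t_m\downarrow0$ such that
\[
|\gamma(t_{m+1})-\gamma(0)|\le\tfrac1m|\gamma(t_m)-\gamma(0)|,
\]
and choose an increasing bijection $\vartheta$ of $\R$ with $\vartheta(0)=0$ and $\vartheta(t_{m+1})=t_m$. Then $\id\times\vartheta$ is an order automorphism of $V$ that is not Lipschitz near $\gamma(0)$. But we have just shown that all order automorphisms of $V$ are smooth.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

In Sections~\ref{sec:ss} and~\ref{sec:ident} we construct a $\Theta$-positive structure from a reduced cone that satisfies condition (3) of Theorem~\ref{thm:main}. In Section~\ref{sec:conv} we construct the anti-automorphism of $U^{>0}$. The proofs are completed in Section~\ref{sec:end}.

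\subsection{Semisimplicity}\label{sec:ss}

Let $N$ be nontrivial, let $S$ be reduced, and suppose that $\Omega$ is order isomorphic to $(e,y)$. Translating, we obtain an order isomorphism
\[
F\colon\Omega\to I:=(y^{-1},e).
\]
The sets $\Omega$ and $I$ are connected by Lemma~\ref{lem:basic}. By Theorems~\ref{thm:liouville} and~\ref{thm:finite}, $F$ induces an automorphism $\sigma$ of $\fg$ with $\sigma(\fp_x)=\fp_{F(x)}$ for $x\in\Omega$. Put
\[
\fq=\sigma^{-1}(\fp_e).
\]
We will see that $\fq$ plays the role of the isotropy algebra at infinity. Write $\fg_{<0}$ and $\fg_{\ge0}$ for the sums of the homogeneous components of negative and of nonnegative degree. Then $\fg_{\ge0}\subset\fp_e$. The fields in $\fg_{<0}$ are complete, because their component of weight $\lambda$ depends only on coordinates of weight less than $\lambda$.

\begin{lemma}\label{lem:infinity}
The algebra $\fq$ is invariant under left translations and contains every complete field in $\fg$. Moreover,
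\begin{equation}\label{eq:transverse}
\fp_e+\fp_x=\fg\qquad\text{for all }x\in\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Call a sequence $(x_m)$ in $N$ \emph{escaping} if, for every $z\in N$, we have $x_m\gg z$ for large $m$. An example is $x_m=\delta_my$. For small $r$ the point $\delta_r(y)^{-1}$ lies in $I$. So if $(x_m)$ is escaping, then $F(x_m)$ eventually lies in
\[
[\delta_r(y)^{-1},e]=\delta_r[y^{-1},e].
\]
By Lemma~\ref{lem:basic}(2) this means that $F(x_m)\to e$. Hence $\fp_{x_m}\to\fq$.

Order automorphisms of $N$ send escaping sequences to escaping sequences, so they preserve $\fq$. In particular, every complete field in $\fg$ normalizes $\fq$. Now $\fp_e$ is its own normalizer, since $E\in\fp_e$ and $[E,u](e)=-D(u(e))$ with $D$ invertible. So $\fq$ is its own normalizer too, and it contains all complete fields.

The right-invariant fields are complete, so $\fq+\fp_x=\fg$ for all $x$. Applying $\sigma$ gives $\fp_e+\fp_z=\fg$ for $z\in I$. Every point of $\Omega^{-1}$ has a dilate in $I$, so this holds for all $z\in\Omega^{-1}$. Translation by $z^{-1}$ gives \eqref{eq:transverse}.
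\end{proof}

\begin{theorem}\label{thm:ss}
The Lie algebra $\fg$ is semisimple.
\end{theorem}

\begin{proof}
Otherwise let $\fa$ be the last nonzero term of the derived series of the radical. It is an abelian ideal that is invariant under all automorphisms of $\fg$, including those induced by $F$, by left translations and by dilations. In particular $\fa$ is graded. Also, the subspace $\fm=\{u(x):u\in\fa\}$ of $\fn$ is independent of $x$, nonzero and dilation-invariant.

Since $\fg_{<0}\subset\fq$ and $\fg_{\ge0}\subset\fp_e$, we have $\fa=(\fa\cap\fq)+(\fa\cap\fp_e)$. By translation, $\fa=(\fa\cap\fq)+(\fa\cap\fp_x)$ for every $x$. Take $x\in\Omega$ and apply $\sigma$. With $z=F(x)\le e$, we obtain
\[
\fa=(\fa\cap\fp_e)+(\fa\cap\fp_z).
\]
So there is a subspace $\fc\subset\fa\cap\fp_e$ that evaluation at $z$ maps isomorphically onto $\fm$.

Let $Z\in\fm$ and $\gamma(t)=z\exp(tZ)$. Locally, $\gamma$ is an integral curve of a time-dependent field with values in $\fa$. As $\fa$ is abelian, the flow of that field preserves every $v\in\fa$. Hence the set of $t$ with $v(\gamma(t))=0$ is open and closed. It follows that evaluation at $\gamma(t)$ maps $\fc$ isomorphically onto $\fm$ for every $t\in\R$.

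Thus $\gamma$ is an integral curve of a smooth time-dependent field $v_t\in\fc$. These fields commute, so for $t$ near $t_0$ the point $\gamma(t)$ is the image of $\gamma(t_0)$ under the time-one flow of $\int_{t_0}^tv_s\,ds\in\fc$. This flow fixes $e$ and is an order isomorphism. So the set of $t$ with $\gamma(t)\le e$ is open and closed, and it contains $0$.

We have shown that $z\exp(\fm)\subset S^{-1}$. Applying $\delta_r$ and letting $r\to0$ gives $\exp(\fm)\subset S^{-1}$. This contradicts $S\cap S^{-1}=\{e\}$.
\end{proof}

\subsection{Identification of the semigroup}\label{sec:ident}

\begin{proposition}\label{prop:ident}
Under the assumptions of Section~\ref{sec:ss}, condition {\normalfont(4)} of Theorem~\ref{thm:main} holds.
\end{proposition}

\begin{proof}
Give $\fg$ the negative of the bracket of vector fields, as is appropriate for a left action, and let $G$ be its adjoint group. The operator $\ad E$ is diagonalizable over $\R$, so $\fg_{\ge0}$ is a parabolic subalgebra. Hence so is the larger algebra $\fp^-:=\fp_e$. It contains no nonzero ideal, because an ideal is invariant under left translations and would then vanish at every point.

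Choose a Cartan subspace containing $E$, and let $\fu$ be the sum of the restricted root spaces that are not contained in $\fp^-$. Then $\fu$ is the nilradical of a parabolic subalgebra $\fp=\fl\oplus\fu$ opposite to $\fp^-$. We have
\[
\fg=\fu\oplus\fp^-,\qquad\fu\subset\fg_{<0},\qquad[E,\fu]\subset\fu .
\]
The fields in $\fu$ are complete. By the theorem of Palais \cite{Pal}, they integrate to an action of the simply connected group $U$ on $N$, and this action is by order automorphisms. The orbit of $e$ is open and dilation-invariant, so it is all of $N$. The orbit map $U\to N$ is then a covering of a simply connected space, and hence a diffeomorphism.

We use it to identify $N$ with $U$. The order is left-invariant for the group $U$. So it is defined by the closed semigroup $T\subset U$ that corresponds to $S$, and $T\cap T^{-1}=\{e\}$. By equivariance, the field $v\in\fg$ has at $x\in U$ the left-trivialized value given by the projection of $\Ad(x^{-1})v$ onto $\fu$ along $\fp^-$. This is the standard action of $\fg$ on the open cell $U\subset G/P^-$. In particular $\fp_x=\Ad(x)\fp^-$, so the interior of $T$ lies in $O$ by \eqref{eq:transverse}. Also $\fl$ generates the action of $L^\circ$ on $U$ by conjugation, so $T$ is $L^\circ$-invariant.

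Write $U=\prod_iU_i$ according to the simple factors of $G$. Each projection $U\to U_i$ is a limit of conjugations by elements of $L^\circ$, obtained by contracting the other factors with their own dilations. Hence $T=\prod_i(T\cap U_i)$. Theorem~\ref{thm:GW}(2) applies to each factor, and gives $T=U^{\ge0}$ for a $\Theta$-positive structure on $G$.
\end{proof}

\subsection{Reversing the order of $U^{>0}$}\label{sec:conv}

The next result is in essence the dihedral symmetry of positive quadruples of flags \cite{GLW}. We include a proof from Theorem~\ref{thm:GW}(1).

\begin{proposition}\label{prop:conv}
For every $\Theta$-positive structure, $U^{>0}$ has an order anti-automorphism $\Phi$. It can be chosen to satisfy $\Phi\circ\delta_s=\delta_{1/s}\circ\Phi$ for all $s>0$.
\end{proposition}

\begin{proof}
Put $S=U^{\ge0}$ and $\Omega=U^{>0}$. Let $M=G/P^-$, and let $o,\infty\in M$ be the points with stabilizers $P^-$ and $P$. Two points of $M$ are \emph{transverse} if their stabilizers are opposite. We identify $U$ with the set $U\cdot o$ of points transverse to $\infty$, so that $o=e$. Then $x,x'\in U$ are transverse exactly when $x^{-1}x'\in O$. The group $U^-$ acts simply transitively on the points transverse to $o$. The dilations extend to $M$, and they attract all these points to $\infty$ as $s\to\infty$.

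Let $y\in\Omega$, and let $g_y\in U^-$ be the element with $g_y\infty=y$. We claim that $g_y$ restricts to an order isomorphism from $\Omega$ onto $I=(e,y)$.

The points $y_s=y\delta_s(y)$, with $y_0=y$ and $y_\infty=\infty$, form a path in $M$ that stays transverse to $o$. Write $y_s=g_s\infty$ with $g_s\in U^-$. Then $g_s$ is a path from $g_0=g_y$ to the identity. Every $z\in I\cup\{e\}$ satisfies $z\ll y_s$ for $s<\infty$. So $z$ is transverse to all the $y_s$, and the path $g_s^{-1}z$ stays in $U$. Transversality is $G$-invariant, and $\Omega$ is a component of $O$. Therefore
\[
z\ll z'\iff g_y^{-1}z\ll g_y^{-1}z'\qquad\text{for }z,z'\in I\cup\{e\}.
\]
So $g_y^{-1}$ is an order isomorphism from $I$ onto an open subset of $\Omega$.

This subset is also closed in $\Omega$. Indeed, if $x\in\Omega$ lies in its closure, then $z=g_yx$ lies in the compact set $[e,y]$. Since $x$ is transverse to $o$ and $\infty$, the point $z$ is transverse to $e$ and $y$. Thus $z$ and $z^{-1}y$ lie in $S\cap O=\Omega$, and $z\in I$. As $\Omega$ is connected, the claim follows.

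Let $\iota$ be the automorphism of $\fg$ that acts by $(-1)^j$ on the eigenspace of $\ad H$ with eigenvalue $j$. It acts on $M$ and fixes $o$ and $\infty$. On $U$ it is a group automorphism with $\iota(S)=S^{-1}$, so it reverses the order. With $y'=\iota(y)^{-1}\in\Omega$, the map $L_{y'}\circ\iota$ is an anti-isomorphism from $(e,y)$ onto $(e,y')$. Hence
\[
\Phi=g_{y'}^{-1}\circ L_{y'}\circ\iota\circ g_y
\]
is an anti-automorphism of $\Omega$. It is induced by an automorphism of $\fg$ that exchanges $\fp$ and $\fp^-$. Such an automorphism sends $H$ to $-H$, which gives the last assertion.
\end{proof}

\subsection{Conclusion of the proofs}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:conv} shows that (4) implies (1), and (1) trivially implies (2).

Assume (2), and let $\Phi\colon\Omega\to\Omega'$ be an anti-isomorphism. By Lemma~\ref{lem:basic}(4), applied with the opposite cone on the target, $\Phi$ reverses $\ll$. So for $y\in\Omega$ it maps $(e,y)$ onto $\Phi(y)\Omega'$, which is a translate of $\Omega'$. Thus $(e,y)$ and $\Omega$ are both anti-isomorphic to $\Omega'$, and (3) follows.

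Assume (3). By Lemma~\ref{lem:split} we may identify $N$ with $N_0\times\R^m$, where $N_0$ has a reduced cone with interior $\Omega_0$. Then (3) gives an isomorphism of directed sets
\[
\Omega_0\times\R^m\cong I_0\times\R^m,\qquad I_0=(e,y_0)\subset N_0 .
\]
Apply Theorem~\ref{thm:hash} with $A_0=\Omega_0$, $A_0'=I_0$ and $A_i=A_i'=\R$ for $1\le i\le m$. A totally ordered product has at most one factor with more than one point. So for $i\geq 1$, each of $Z_{0i}$ and $Z_{i0}$ is a point or is isomorphic to $\R$. Corollary~\ref{cor:nofactor} excludes the second possibility. Hence $\Omega_0\cong Z_{00}\cong I_0$.

By Proposition~\ref{prop:ident}, condition (4) holds for $N_0$ if this group is nontrivial. Each factor $\R$ is the ordered unipotent group of $\mathrm{PSL}_2(\R)$. So (4) holds for $N$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strat}]
We first check that $S_\cC$ is a cone. Choose a homomorphism $\tau\colon N\to\R$ with $\tau(\exp X)\ge|X|$ for $X\in\cC$. A product $x$ of elements of $\exp\cC$ is the endpoint of a horizontal curve of length at most $\tau(x)$. By dilation, its homogeneous components satisfy
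\begin{equation}\label{eq:box}
x_1\in\cC,\qquad|x_j|\le C\tau(x)^j .
\end{equation}
These conditions pass to the closure, so $S_\cC\cap S_\cC^{-1}=\{e\}$. A submanifold of maximal dimension contained in $S_\cC$ is tangent to every left-invariant field with value in $\cC$, and hence to all their brackets. So $S_\cC$ has nonempty interior. It also follows from \eqref{eq:box} that $\cC$ is the set of initial velocities of smooth curves $\gamma\colon[0,1)\to S_\cC$ with $\gamma(0)=e$.

(1) For a $\Theta$-positive structure we have $U^{\ge0}=S_{\cC'}$ with $\cC'=\bigoplus_\alpha c_\alpha$, by the Trotter product formula. If $\Omega$ is anti-isomorphic to itself, Theorem~\ref{thm:main} gives a diffeomorphism $f\colon N\to U$ that is an order isomorphism and fixes $e$. By the last observation, $df$ carries the left-invariant cone field defined by $\cC$ onto the one defined by $\cC'$. In particular it preserves the horizontal distributions. It therefore induces an isomorphism of their graded symbol algebras, which are $\fn$ and $\fu$ (see \cite{Tan}). This isomorphism agrees with $df_e$ on $\fn_1$, so it maps $\cC$ onto $\cC'$ and $S_\cC$ onto $U^{\ge0}$. The converse is Proposition~\ref{prop:conv}.

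(2) If $\cC'$ is polyhedral, so is each $c_\alpha$. The connected group $L^\circ$ then preserves each extreme ray of $c_\alpha$, so $\dim\fu_\alpha=1$ by irreducibility. It follows that no root in $\Theta$ is joined in the Dynkin diagram to a simple root outside $\Theta$. Hence $\Theta$ consists of all simple roots, and $G$ is split by the classification \cite[Theorem 1.1]{GW}. By Serre's theorem, $\fu$ is presented by the Serre relations on simple root vectors, which we choose to span the half-lines $c_\alpha$. Conversely, these relations identify $(N,S_\cC)$ with Lusztig's semigroup in the split group with Cartan matrix $(a_{ij})$.
\end{proof}

We close by showing that the order alone does not determine the group law.

\begin{example}\label{ex:heis}
Write a real symmetric $2\times2$ matrix as $x=(a,b,c)$, with diagonal entries $a$ and $c$. Define
\[
x*x'=x+\begin{pmatrix}1&0\\a&1\end{pmatrix}x'\begin{pmatrix}1&a\\0&1\end{pmatrix}
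=(a+a',\ b+b'+aa',\ c+c'+2ab'+a^2a').
\]
This is a Heisenberg group with dilations $(sa,s^2b,s^3c)$. The positive semidefinite matrices form a cone in it, and the associated order is the usual Loewner order. So matrix inversion is an anti-automorphism of the interior. The group $U$ constructed in Proposition~\ref{prop:ident} is the additive group of symmetric matrices, which is commutative, whereas $N$ is not.
\end{example}

\end{document}
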